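\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\G}{\mathbb{G}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{The strong Tits alternative in large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F\ni 1$ be a finite symmetric subset of $GL_d(K)$ generating a group that is not virtually solvable. We find two free generators in $F^N$ with $N=d^{O(d)}$, whatever the field $K$. We obtain $N=d^{O(1)}$, which is optimal up to the exponent, in positive characteristic, for neat groups, and for groups whose adjoint traces are not all cyclotomic integers. We prove matching bounds for the height gap, and deduce that closed hyperbolic $n$-manifolds have Margulis constant at least $n^{-O(1)}$.
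\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to bound the constant of Breuillard's strong Tits alternative in terms of the dimension.

\begin{theorem}\label{main}
There is an absolute constant $C\in\mathbb N$ with the following property. Let $K$ be any field, and let $F$ be a finite symmetric subset of $GL_d(K)$ containing $1$, such that $\Gamma=\langle F\rangle$ is not virtually solvable. Then $F^N$ contains two free generators of a non-abelian free group, with
\[ N=d^{Cd}. \]
The same holds with
\[ N=d^{C} \]
in each of the following cases:
\begin{itemize}
\item[(a)] $K$ has positive characteristic;
\item[(b)] $K$ has characteristic zero and $\Gamma$ is neat;
\item[(c)] $K$ has characteristic zero and some adjoint trace of $\Gamma$ is not a cyclotomic integer.
\end{itemize}
\end{theorem}

Following Borel, $\Gamma$ is \emph{neat} if the eigenvalues of each of its elements generate a torsion-free group. Every finitely generated linear group in characteristic zero has a neat subgroup of finite index. To define adjoint traces, let $\mathbb L$ be the Zariski closure of $\Gamma$, and let $\mathfrak s$ be the Lie algebra of the quotient of $\mathbb L^0$ by its solvable radical. Conjugation gives a representation $\Ad_{\mathfrak s}$ of $\Gamma$ on $\mathfrak s$, and the \emph{adjoint traces} are the values of its character.

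Tits \cite{Tits} proved that $\Gamma$ contains a free pair. Building on work of Eskin, Mozes and Oh \cite{EMO} on free semigroups, Breuillard and Gelander \cite{BrGe} bounded its length in terms of $\Gamma$. Breuillard \cite[Theorem 1.1]{strong} then showed that some bound $N(d)$ works for all $F$ and all $K$. His proof rests on the height gap theorem \cite{HG}: when $K=\overline{\Q}$, the normalized height $\hh(F)$, recalled in Section \ref{heights}, is at least some $\eps(d)>0$.

These constants are effective, but we know of no explicit bound for $N(d)$ in the literature, and none is stated for $\eps(d)$ in \cite{HG}; see the comments in \cite[\S1.1]{BB}. Chen, Hurtado and Lee \cite[\S4]{CHL} bound $\eps(d)$ in terms of an escape constant and of the length of an almost law on $U(d)$, for which they indicate a doubly exponential estimate. They also record Breuillard's question whether $\eps(d)\ge d^{-O(1)}$.

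Our second theorem answers this question for symmetric sets in cases (b) and (c), and isolates the only possible obstruction. In characteristic zero, let $\tau(F)$ be the least $m$ such that, for some $\gamma\in F^m$, the operator $\Ad_{\mathfrak s}(\gamma)$ has an eigenvalue which is not a root of unity.

\begin{theorem}\label{second}
Let $F$ be as in Theorem \ref{main}, with $K$ of characteristic zero. Then one may take $N=d^C\tau(F)$. If $K=\overline{\Q}$, then
\[ \hh(F)\ \ge\ \max\Big\{d^{-Cd},\ \frac1{d^{C}\tau(F)}\Big\}. \]
In cases (b) and (c) one has $\tau(F)\le d^8$.
\end{theorem}

\begin{remark}
In each of (a), (b), (c), no bound smaller than $d/2$ is possible. Let $F$ consist of $1$ and the elementary matrices $1\pm tE_{i,i+1}$, $i\in\Z/d\Z$. Take $t=3$ for (b), and $t$ transcendental for (a) and (c). The group $\Gamma$ contains $1+tE_{12}$ and $1+t^{d-1}E_{21}$, so it is not virtually solvable. But two words of length less than $d/2$ together omit some index $i$, and therefore generate a nilpotent group. See \cite{GH,SS} for examples with small growth rate in large dimension.
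\end{remark}

\begin{remark}
We do not prove a polynomial bound in complete generality. For an arbitrary subgroup of $GL_d(\Z)$, for instance, we only obtain $d^{Cd}$. Remark \ref{left} describes what is missing.
\end{remark}

\textit{Comments on the proof.}

From \cite{strong} we keep the plan of using heights to select a place at which to play ping-pong. We also use the theorems of \cite{strong,HG} quoted above for simple groups of absolutely bounded rank. This leaves the classical groups of large rank, which need different arguments.

We give two proofs of the height gap for these groups. The first observes that a Gram determinant $\det(\tr(g_ig_j)^T)$ is divisible by a large power of a large divisor of $T!$. The second starts from an eigenvalue which is not a root of unity, and produces a spectral projection that is almost orthogonal at most places. If the height is too small, this projection commutes with all its conjugates. This is an approximate form of the Eichler--Kneser theorem on orthogonal decompositions of lattices. As in \cite{CHL}, the product formula is applied to a quantity that is small on unitary groups.

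The main difficulty in choosing a place is that a matrix has exponentially many sums of eigenspaces, so one cannot afford a height estimate for each of them. Instead we use an interpolation determinant, a standard tool of transcendence theory, to find one place at which \emph{every} polynomial of moderate degree is nearly as large on short words as on the maximal bounded subgroup (Proposition \ref{place}). In degree two this gives exponential growth, with no use of proximality; compare the ping-pong with overlaps of Becker and Breuillard \cite{BB}. Growth gives fast escape from hypersurfaces. We can then apply the proposition in higher degree, and it supplies all the transversality that Tits' construction needs.

\medskip
\textit{Some consequences.}

The growth gap and the spectral gap of \cite{strong} become explicit.

\begin{corollary}\label{corgrowth}
(Growth and spectral gap) With $F$ and $N$ as in Theorem \ref{main}, one has $\lim\frac1m\log|F^m|\ge(\log2)/N$. Moreover, every unit vector of $\ell^2(\Gamma)$ is moved by at least $c/N$ by some element of $F$, where $c>0$ is absolute.
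\end{corollary}

The usual packing proof of the Margulis lemma in hyperbolic $n$-space $\mathbf H^n$ gives a constant that decays at least exponentially with $n$. The next statement applies in particular to all closed hyperbolic manifolds.

\begin{corollary}\label{margulis}
(Polynomial Margulis lemma) There is an absolute constant $C'$ with the following property. Let $n\ge2$, let $\Lambda$ be a discrete torsion-free group of isometries of $\mathbf H^n$ without parabolic elements, and let $x\in\mathbf H^n$. Then the elements of $\Lambda$ that move $x$ by at most $n^{-C'}$ generate a cyclic group.
\end{corollary}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Classical groups, norms and spectral radius}\label{local}

In this section we fix notation and collect the local estimates. All implied constants in the paper are absolute.

In Sections \ref{local}--\ref{PP}, $\G$ is one of $SL_n$, $Sp_n$, $SO_n$, where $n\ge n_0$ and $n_0$ is a sufficiently large absolute constant. Put $i^*=n+1-i$. We use the forms $\sum_{i<i^*}x_i\wedge x_{i^*}$ and $\sum_{i\le i^*}x_ix_{i^*}$. These groups are smooth over $\Z$ with geometrically connected fibres; for $SO_n$ see \cite[Appendix C]{Con}. Over a ground field of characteristic $2$ we exclude $SO_n$ with $n$ odd, so that $\G$ is absolutely irreducible on its natural module. Let $\T$ and $\mathbb B$ be the diagonal and upper triangular subgroups.

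Let $E_T$ be the space of functions on $\G$ given by polynomials of degree at most $T$ in the matrix entries. Its dimension is at most $(n^2+1)^T$, and also at most $(T+1)^{n^2}$. The following linear form of escape from subvarieties is standard; compare \cite{BB}.

\begin{lemma}\label{linear}
Let $F\ni1$ be a symmetric generating set of a group $\Gamma$. If $w$ is a vector in an $m$-dimensional representation, then $F^mw$ and $\Gamma w$ have the same span. In particular, if $\Gamma$ is Zariski-dense in $\G$, then no non-zero element of $E_T$ vanishes on $F^{\dim E_T}$.
\end{lemma}

\begin{proof}
The spans of the sets $F^jw$ increase strictly until they are $\Gamma$-invariant. For the second assertion take for $w\in E_T^*$ the evaluation at $1$.
\end{proof}

\subsection{Minimal norms}
Let $k$ be either $\C$ or the algebraic closure of a complete discretely valued field with perfect residue field. Put $\eps=1$ in the first case and $\eps=0$ in the second. Give $k^n$ the Hermitian norm or the sup norm accordingly. (When dealing with $SO_n(\C)$ for odd $n$, we give the middle basis vector length $\sqrt2$.)

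Let $U$ be the group of isometries in $\G(k)$. If $k=\C$, it is a maximal compact subgroup, hence connected. Otherwise it is $\G(\mathcal O_k)$. It contains monomial representatives of the Weyl group, and one has the Cartan and Iwasawa decompositions
\[ \G(k)=U\,\T(k)\,U=U\,\mathbb B(k). \]
In the ultrametric case these follow from \cite{BT}, applied over finite extensions. We write $s_1(g)\ge\dots\ge s_n(g)$ for the singular values of $g$, and $\|g\|_2$ for the Hilbert--Schmidt norm when $k=\C$. For a finite set $S$ of matrices put
\[ \|S\|=\max_{g\in S}\|g\|,\qquad \rho(S)=\lim_m\|S^m\|^{1/m}=\inf_m\|S^m\|^{1/m}. \]

The first part of the next lemma goes back to Rota and Strang. The third is a comparison of the kind used in \cite{HG}.

\begin{lemma}\label{norms}
Let $S\subset SL_n(k)$ be finite and let $\theta>\rho(S)$.
\begin{itemize}
\item[(a)] Some $GL_n(k)$-conjugate of $S$ has norm at most $n^{\eps/2}\theta$.
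\item[(b)] If $k=\C$ and $g_1,\dots,g_m\in S$, then $\frac1m\sum_i\|cg_ic^{-1}\|_2^2\le n\theta^2$ for some $c\in GL_n(\C)$.
\item[(c)] If $S\subset\G(k)$ is symmetric, then
\[ \inf_{c\in\G(k)}\log\|cSc^{-1}\|\le\sqrt n\,\big(\log\rho(S)+\tfrac\eps2\log n\big). \]
\end{itemize}
\end{lemma}

\begin{proof}
(a) The elements of $S$ expand the norm $x\mapsto\sup_{m\ge0}\theta^{-m}\|S^mx\|$ by at most $\theta$. If $k=\C$, replace its unit ball by the John ellipsoid. Otherwise we may assume $\theta\in|k^\times|$ and work over a discretely valued subfield, where the unit ball is a lattice.

(b) Put $\Phi(X)=\frac1m\sum g_i^*Xg_i$. The series $H=\sum_{l\ge0}\theta^{-2l}\Phi^l(1)$ converges to a positive definite matrix with $\Phi(H)\le\theta^2H$. For $c=H^{1/2}$, the average in question is $\tr(c^{-1}\Phi(H)c^{-1})\le n\theta^2$.

(c) Let $X$ be the symmetric space of $GL_n(\C)$, or the completed union of the extended buildings of $GL_n$ over finite extensions. It is a complete CAT(0) space, with a base point $o$ such that $d(o,go)^2=\sum\log^2s_i(g)$. By the Cartan decomposition, any two points of $\G(k)o$ can be written $co$ and $cto$, with $c\in\G(k)$ and $t\in\T(k)$. Their midpoint $ct^{1/2}o$ is again in the orbit. So the closure $Y$ of the orbit is convex, and the projection $X\to Y$ is $1$-Lipschitz and $\G(k)$-equivariant \cite[II.2.4]{BH}. By (a) and the symmetry of $S$, some point of $X$ is displaced at most $\sqrt n\log(n^{\eps/2}\theta)$ by $S$. Project it to $Y$, approximate by a point of the orbit, and use $\log\|g\|\le d(o,go)$.
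\end{proof}

\subsection{Norms of polynomials}
For a regular function $f$ on $\G$ over $k$, put $\|f\|=\sup_U|f|$.

\begin{lemma}\label{poly}
Let $f\in E_D$ and $f'\in E_{D'}$ have coefficients in $k$.
\begin{itemize}
\item[(a)] $|f(g)|\le(e^{n\eps}\|g\|)^D\|f\|$ for all $g\in\G(k)$.
\item[(b)] $\|f\|\,\|f'\|\le e^{2n(D+D')\eps}\|ff'\|$.
\item[(c)] Let $W$ be a subspace of $E_T$ and let $R=\dim E_T$. There is a basis of $E_T$, extending a basis of $W$, whose associated Hermitian or sup norm $\|\cdot\|'$ satisfies $\|P\|\le\|P\|'\le R^\eps\|P\|$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Write $g=utu'$. As a function of $t\in\T(k)$, $f(utu')$ is a combination of at most $(n+1)^D$ distinct characters, each a product of at most $D$ diagonal entries. Restriction to $\T(k)\cap U$ shows that the coefficients are bounded by $\|f\|$.

(b), (c) Suppose first that $k$ is ultrametric. The $\Z$-module $\Z[\G]$ is free, because it embeds in the coordinate ring of the big cell. Fix a basis. If the largest coefficient of $f$ has absolute value $1$, then $f$ has non-zero reduction. The special fibre is integral and its points lift to $U$, so $\|f\|=1$. Thus $\|\cdot\|$ is the sup norm in this basis, and it is multiplicative. This gives (b), and (c) follows by Gaussian elimination.

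Now let $k=\C$. Then (c) is John's theorem. For (b), let $|f|$ and $|f'|$ attain their maxima on $U$ at $u_1$ and $u_2$. Choose $u\in U$ with $u_1^{-1}u_2\in u\T u^{-1}$. Composing $f$ and $f'$ with $t\mapsto u_1utu^{-1}$ gives Laurent polynomials in fewer than $n$ variables. Their exponents lie in $[-D,D]$ and $[-D',D']$, and their maxima on the compact torus are $\|f\|$ and $\|f'\|$. By Mahler's inequality \cite[\S1.6]{BoGu}, these maxima are at most $4^{nD}$ and $4^{nD'}$ times the respective Mahler measures. The Mahler measure is multiplicative and is at most the maximum, so (b) follows.
\end{proof}

\section{Normalized height and two height gaps}\label{heights}

In this section we prove the two arithmetic estimates.

Until the end of Section \ref{PP}, $K$ is a number field or the function field of a curve over an algebraically closed field. The set $F\subset\G(K)$ is finite and symmetric, contains $1$, and generates a Zariski-dense subgroup $\Gamma$.

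For a place $v$ of $K$, let $k_v$ be the algebraic closure of the completion $K_v$. We use the notation of Section \ref{local} with an index $v$. The product formula is $\sum_vw_v\log|x|_v=0$ for $x\ne0$. For a function field, $w_v=1$ and $|x|_v=e^{-\mathrm{ord}_vx}$. For a number field, $|\cdot|_v$ extends a standard absolute value of $\Q$ and $w_v=[K_v:\Q_v]/[K:\Q]$, so that $\sum w_v\eps_v=1$. The normalized height of \cite{HG} is
\[ \hh(F)=\sum_vw_v\log\rho_v(F). \]
This definition applies to any finite set of matrices containing $1$. All terms are non-negative, and $\hh(F^m)=m\hh(F)$.

For the rest of this section $K$ is a number field. Enlarging it does not change $\hh(F)$.

\subsection{A Gram determinant}
Put $A=10^8$. We may assume $n_0\ge A^2$.

\begin{proposition}\label{gram}
Let $T=An$. If no non-zero element of $E_T$ vanishes on $F^L$, then $\hh(F)\ge1/L$. In particular, $\hh(F)\ge(n^2+1)^{-An}$.
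\end{proposition}

\begin{proof}
The operators $g^{\otimes T}$, $g\in\G$, span a semisimple algebra, on which the trace form is non-degenerate. Let $R$ be its dimension. By hypothesis it has a basis $g_1^{\otimes T},\dots,g_R^{\otimes T}$ with $g_i\in F^L$. Hence
\[ \Delta=\det\big(\tr(g_ig_j)^T\big)_{i,j\le R}\ne0. \]
The number $R$ is also the dimension of the space of restrictions to $\G$ of homogeneous polynomials of degree $T$. Among the matrix entries, $\dim\G\ge n^2/3$ are algebraically independent on $\G$. So $R\ge(n^2/3)^T/T!$.

Put $j_0=\lceil4T/\log n\rceil$. Call a monomial $x^\alpha$ of degree $T$ in the $n^2$ entries \emph{sparse} if it involves fewer than $T-j_0$ variables. The number of monomials involving exactly $T-j$ variables is
\[ \binom{n^2}{T-j}\binom{T-1}{j}\le\frac{n^{2T}}{T!}\Big(\frac T{n^2}\Big)^j\binom{T-1}j. \]
As $T/n^2\le n^{-1/2}$, the number of sparse monomials is at most
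\[ 6^Tn^{-j_0/2}R\le(6/e^2)^TR\le R/T. \]
If $x^\alpha$ is not sparse, its exponents larger than $1$ add up to at most $2j_0$. The multinomial coefficient $T!/\alpha!$ is then divisible by the integer $Q=T!/(2j_0)!$. Since $\log T\le\frac32\log n$, we have $\log(2j_0)!\le2j_0\log T\le13T$. Therefore
\begin{equation}\label{Q}
(1-1/T)\log Q\ge T\log T-15T.
\end{equation}

We now bound $\Delta$ at each place. As it is invariant under conjugation by $GL_n$, we may conjugate separately at each place. If $v$ is finite, write
\[ \tr(g_ig_j)^T=\sum_\alpha\frac{T!}{\alpha!}\,g_i^\alpha\,({}^tg_j)^\alpha \]
and expand $\Delta$ by the Cauchy--Binet formula. Each term involves $R$ distinct monomials, of which at least $R-R/T$ are not sparse. With Lemma \ref{norms}(a), this gives
\[ |\Delta|_v\le|Q|_v^{R(1-1/T)}\rho_v(F^L)^{2RT}. \]
If $v$ is infinite, Hadamard's inequality gives $|\Delta|_v\le\prod_i\|g_i\|_2^{2T}$. By Lemma \ref{norms}(b) and the inequality of arithmetic and geometric means,
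\[ |\Delta|_v\le n^{RT}\rho_v(F^L)^{2RT}. \]
Apply the product formula, use \eqref{Q}, and divide by $RT$. We obtain
\[ 0\le-\log T+15+\log n+2L\hh(F). \]
Since $\log A>17$, the first assertion follows. The second follows from Lemma \ref{linear}.
\end{proof}

\subsection{Spectral projections}
We need a classical Vandermonde estimate, in the style of Dobrowolski and Mignotte. Here $h$ is the Weil height.

\begin{lemma}\label{vander}
Let $q\ge2$ be an integer. Put $\delta_v=q^{-2}$ if $v$ is infinite and $\delta_v=1$ otherwise. If $\alpha\in K^\times$ is not a root of unity, then
\[ \sum_vw_v\log^+\frac{\delta_v}{|1-\alpha|_v}\le\frac{\log q}{q-1}+q\,h(\alpha). \]
\end{lemma}

\begin{proof}
Let $V=\det(\alpha^{ij})_{0\le i,j<q}=\prod_{i<j}(\alpha^j-\alpha^i)$, which is not zero, and let $p=\binom q2$. We claim that
\[ \log|V|_v\le\eps_v\frac q2\log q+qp\log^+|\alpha|_v-p\log^+\frac{\delta_v}{|1-\alpha|_v}. \]
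If $|1-\alpha|_v\ge\delta_v$, this is Hadamard's inequality. Otherwise each factor of $V$ has absolute value at most $|1-\alpha|_v/\delta_v$; at an infinite place this uses $q(1+q^{-2})^q\le q^2$. Now sum over $v$ and divide by $p$.
\end{proof}

\begin{proposition}\label{idem}
If some $a\in F$ has an eigenvalue that is not a root of unity, then $\hh(F)\ge n^{-22}$.
\end{proposition}

\begin{proof}
Put $S=F^{n^2}$ and $r_v=\log\rho_v(S)$, and suppose that $\sum w_vr_v<n^{-20}$. We may assume that $K$ contains the eigenvalues of $a$. Since $\det a=1$, they are not all congruent modulo roots of unity. Let $\Sigma$ be one congruence class and $\Sigma'$ the set of remaining eigenvalues. Let $\pi\ne0,1$ be the spectral projection of $a$ associated with $\Sigma$.

Take $q=n^4$ in Lemma \ref{vander}. With $(\lambda,\mu)$ ranging over $\Sigma\times\Sigma'$, put
\[ \beta_v=\sum_{\lambda,\mu}\log^+\frac{\delta_v}{|1-\mu/\lambda|_v},\qquad \gamma_v=\min_{\lambda,\mu}|\lambda-\mu|_v. \]
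All eigenvalues of $a$ have absolute value in $[e^{-r_v},e^{r_v}]$. Hence $h(\mu/\lambda)\le2n^{-20}$, and
\begin{equation}\label{beta}
\gamma_v\ge\delta_ve^{-r_v-\beta_v},\qquad\sum_vw_v\beta_v=O(n^{-2}\log n).
\end{equation}
Fix $g,b\in S$. Put $\pi'=g\pi g^{-1}$ and $Y=(\pi\pi'-\pi'\pi)b$.

\smallskip
\noindent\textbf{Claim.} Every non-zero eigenvalue $y\in k_v$ of $Y$ satisfies
\begin{equation}\label{claim}
\log|y|_v\le-\eps_v\log2+(2n+3)\big(2r_v+\beta_v+7\eps_vq^2\sqrt{nr_v}\big).
\end{equation}

Let $\theta>e^{r_v}$. If $v$ is finite, conjugate so that $\|S\|\le\theta$. If $v$ is infinite, conjugate as in Lemma \ref{norms}(b), applied to the six matrices $a^{\pm1},g^{\pm1},b^{\pm1}$. After a further isometric change of basis, $a$ is upper triangular with the eigenvalues from $\Sigma$ first. Then
\[ a=\begin{pmatrix}a_1&B\\0&a_2\end{pmatrix},\qquad \pi=\begin{pmatrix}1&X\\0&0\end{pmatrix},\qquad a_1X-Xa_2=B. \]
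Write the operator $X\mapsto a_1X-Xa_2$ as $\mathcal D+\mathcal N$, where $\mathcal D$ comes from the diagonal parts of $a_1,a_2$ and $\mathcal N$ from their strictly triangular parts. The operator $\mathcal D$ multiplies each entry by some $\lambda-\mu$. The operator $\mathcal N$ moves entries up or to the right. Hence
\begin{equation}\label{sylv}
X=\sum_{l=0}^{n-2}(-\mathcal D^{-1}\mathcal N)^l\,\mathcal D^{-1}B.
\end{equation}
If $v$ is finite, we get $\|\pi\|\le\max(1,\theta/\gamma_v)^n$ and $\|Y\|\le\theta^3\|\pi\|^2$. Letting $\theta\to e^{r_v}$ gives \eqref{claim}.

If $v$ is infinite, put $\eta=\sqrt{6n(\theta^2-1)}$. For our six matrices $z$, the numbers $\|z\|_2^2-n$ are non-negative and have sum at most $\eta^2$. Pairing $z$ with $z^{-1}$ gives $\sum_i(s_i(z)-s_i(z)^{-1})^2\le\eta^2$, so $\|z\|\le1+\eta$. Also, the diagonal of $a$ contributes at least $n$ to $\|a\|_2^2$. So the strictly triangular part of $a$ has Hilbert--Schmidt norm at most $\eta$. By \eqref{sylv},
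\[ \|2\pi-1\|\le1+2\|X\|_2\le(1+2\eta/\gamma_v)^n. \]
Now $4(\pi\pi'-\pi'\pi)$ is the additive commutator of $2\pi-1$ and $2\pi'-1$. Thus
\[ \|Y\|\le\tfrac12(1+2\eta/\gamma_v)^{2n}(1+\eta)^3. \]
In the limit $\theta\to e^{r_v}$ we have $\eta\le e^{r_v}\sqrt{12nr_v}$. By \eqref{beta}, both $1+\eta$ and $1+2\eta/\gamma_v$ are then at most $e^{2r_v+\beta_v}(1+7q^2\sqrt{nr_v})$. This proves the claim.

\smallskip
Sum the right-hand side of \eqref{claim} with the weights $w_v$. By \eqref{beta} and the Cauchy--Schwarz inequality, the result is $-\log2+O(n^{-1/2})<0$. By the product formula, $Y$ has no non-zero eigenvalue. In particular $\tr Y=0$.

By Burnside's theorem and Lemma \ref{linear}, $S$ spans the matrix algebra. As $b\in S$ was arbitrary, $\pi$ commutes with $g\pi g^{-1}$ for all $g\in S$. By Lemma \ref{linear} again, this holds for all $g\in\Gamma$. So the conjugates of $\pi$ under $\Gamma$ are commuting idempotents, and there are only finitely many of them. Hence a subgroup of finite index in $\Gamma$ centralizes $\pi$. This subgroup is Zariski-dense in $\G$, contradicting irreducibility.
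\end{proof}

\section{Choice of a place}

In this section we find a place at which a ball of $\Gamma$ can play the role of $U$. Here and in the next two sections we assume:
\begin{itemize}
\item[(H)] either $K$ is a function field and $\hh(F)>0$, or $K$ is a number field and $\hh(F)\ge1$.
\end{itemize}
In both cases $\sum w_v\eps_v\le\hh(F)$.

\begin{proposition}\label{place}
Let $1\le D\le T$, and put $R=\dim E_T$ and $R'=\dim E_{T-D}$. Suppose that no non-zero element of $E_T$ vanishes on $F^L$, and that $T$, $L$ and $R/R'$ are at most $n^{O(1)}$. Then there are $g_1,\dots,g_R\in F^L$, a field $k=k_v$ and a number $M\ge2$ with the following properties, after conjugating by an element of $\G(k)$ and, if $v$ is ultrametric, replacing $|\cdot|_v$ by a positive power.
\begin{itemize}
\item[(i)] $\|F^L\|\le M\le\rho(F)^{n^{O(1)}}$.
\item[(ii)] Let $f_i\in E_{D_i}$ be any functions with coefficients in $k$, where $D_i\ge1$ and $\sum D_i\le D$. Then there is $j$ such that $|f_i(g_j)|\ge\|f_i\|/M$ for all $i$.
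\end{itemize}
\end{proposition}

By (i), for each $m\ge1$ there is an element of $F^{mn^{O(1)}}$ of norm at least $M^m$. Note that $R$ may be exponentially large. Only the ratio $R/R'$ matters.

\begin{proof}
Choose a basis $P_1,\dots,P_R$ of $E_T$ consisting of monomials, and points $g_j\in F^L$ with
\[ \Delta=\det(P_i(g_j))\ne0. \]
Since $\G$ has no non-trivial character, its action on $E_T$ by conjugation has determinant $1$. So $\Delta$ does not change when all $g_j$ are conjugated by an element of $\G(k_v)$. Put
\[ r_v=\log\rho_v(F),\qquad\lambda_v=nLT(r_v+\eps_v),\qquad x_v=7\lambda_v-\frac1R\log|\Delta|_v. \]
If $\lambda_v=0$, then Lemma \ref{norms}(c) gives $|\Delta|_v\le1$, so $x_v\ge0$.

Suppose that $\lambda_v>0$. By Lemma \ref{norms}(c) we may conjugate so that $\log\|F\|\le n(r_v+\eps_v)$. Lemma \ref{poly}(a) then gives
\begin{equation}\label{upper}
|P(g_j)|\le e^{2\lambda_v}\|P\|\qquad(P\in E_T).
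\end{equation}
Let $f\in E_D$ have coefficients in $k_v$ and norm $1$, and put $\kappa=\max_j|f(g_j)|$. The subspace $W=fE_{T-D}$ has dimension $R'$. By \eqref{upper} and Lemma \ref{poly}(b),
\[ |P(g_j)|\le\kappa e^{4\lambda_v}\|P\|\qquad(P\in W). \]
Let $Q_1,\dots,Q_R$ be the basis given by Lemma \ref{poly}(c). Since $R^{\eps_v}\le e^{\lambda_v}$, expanding the determinant gives $|\det(Q_i(g_j))|\le\kappa^{R'}e^{5R\lambda_v}$. Moreover $\|P_i\|'\le(2^TR)^{\eps_v}\le e^{2\lambda_v}$, so the determinant of the $P_i$ in this basis has absolute value at most $e^{2R\lambda_v}$. Thus $|\Delta|_v\le\kappa^{R'}e^{7R\lambda_v}$. In other words, for every $f\in E_D$,
\begin{equation}\label{lower}
\max_j|f(g_j)|\ge e^{-x_vR/R'}\|f\|.
\end{equation}
Taking $f=1$ shows that $x_v\ge0$ in this case too.

By the product formula and (H),
\[ \sum_vw_v(x_v+\eps_v)\le15nLT\sum_vw_vr_v. \]
Hence there is a place with $r_v>0$ and $x_v+\eps_v\le15nLT\,r_v$. Fix it. If it is archimedean, then $r_v\ge n^{-O(1)}$. If it is ultrametric, we rescale the absolute value so that $r_v=1$; the local inequalities above are homogeneous and remain valid.

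Finally, let $f_i$ be as in (ii); we may assume that they have norm $1$. There are at most $D$ of them, so by Lemma \ref{poly}(b) their product has norm at least $e^{-2nD^2\eps_v}$. Apply \eqref{lower} to the product and \eqref{upper} to the factors. This gives $j$ such that, for all $i$,
\[ -\log|f_i(g_j)|\le x_vR/R'+2nD^2\eps_v+2D\lambda_v\le n^{O(1)}r_v. \]
So $M=\exp(n^{O(1)}r_v)$ has all the required properties.
\end{proof}

\section{Growth and escape from hypersurfaces}

Lemma \ref{linear} allows us to use Proposition \ref{place} only in bounded degree. In this section we remove that restriction.

\begin{proposition}\label{growth}
Under (H), there is $\ell\le n^{O(1)}$ such that $|F^{m+\ell}|\ge2|F^m|$ for all $m\ge0$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{place} with $D=T=2$ and $L=n^4$. This is allowed by Lemma \ref{linear}, since $R\le n^4$.

Choose $b\in F^{n^{O(1)}}$ with $\|b\|\ge M^{n+6}$. The Cartan decomposition shows that $g\mapsto\tr(bg)$ has norm at least $\|b\|$, because the diagonal entries are distinct characters of $\T$. So some $a=bg_j$ has $|\tr a|\ge M^{n+5}\ge nM^5$. It therefore has eigenvalues $\lambda,\mu$ with $|\lambda|\ge M^5$ and $|\mu|<1$. Let $\varphi,\psi$ be linear forms of norm $1$ on $k^n$ with $\varphi\circ a=\lambda\varphi$ and $\psi\circ a=\mu\psi$.

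Up to scalars, $\varphi$ and $\psi$ lie in the $\G(k)$-orbit of the last coordinate form $x_n$. For $SO_n$ this follows from Witt's theorem, since $\lambda^2,\mu^2\ne1$ forces the corresponding vectors to be singular. By the Iwasawa decomposition, each of $\varphi,\psi$ is proportional to some $x_n\circ u$ with $u\in U$. Likewise, for $\gamma\in\Gamma$, the vector $\gamma e_1$ is proportional to some $ue_1$. The Weyl group can send $e_1$ to $\pm e_n$. It follows that the functions $g\mapsto\varphi(g\gamma e_1)$ and $g\mapsto\psi(g\gamma e_1)$ both have norm $\|\gamma e_1\|$.

By (i) and (ii), for each $\gamma\in\Gamma$ there is $j$ such that $g_j\gamma$ lies in
\[ \mathcal X=\{g\in\Gamma:\ \psi(ge_1)\ne0,\ M^{-2}\le|\varphi(ge_1)/\psi(ge_1)|\le M^2\}. \]
Thus $|\mathcal X\cap F^{m+L}|\ge|F^m|/R$. The sets $a^i\mathcal X$, $0\le i<2R$, are pairwise disjoint because $|\lambda/\mu|>M^4$. The result follows.
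\end{proof}

Escape by means of Bezout's theorem originates in \cite{EMO}. Becker and Breuillard \cite{BB} proved that the escape time is logarithmic in the degree, with a constant depending on $\G$. The next lemma makes this constant polynomial in $n$ and in the inverse of the growth rate. It does not use (H).

We use two standard facts \cite{Hei}. If a subset of affine $p$-space is defined by equations of degree at most $T$, then the degrees of its irreducible components add up to at most $T^p$. An irreducible variety of degree $B$ is defined, as a set, by equations of degree at most $B$.

\begin{lemma}\label{escape}
Let $T\ge n$. If a non-zero $f\in E_T$ vanishes on $F^{n^2(m+n^2)}$, then $|F^m|\le T^{2n^4}$.
\end{lemma}

\begin{proof}
We work over $\overline K$. Put $l=m+n^2$ and $B=T^{n^2}$. For $0\le j\le n^2$, let
\[ Y_j=\{g\in\G:\ f(\gamma g)=0\text{ for all }\gamma\in F^{jl}\}. \]
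The group $\G$ is a connected component of a set of matrices defined by equations of degree at most $n$. So the degrees of the components of $Y_j$ add up to at most $B$. The sets $Y_j$ decrease and contain $1$, so $\dim Y_j=\dim Y_{j+1}$ for some $j$. Let $Z$ be a component of $Y_{j+1}$ of this dimension. For $\gamma\in F^l$, the translate $\gamma Z$ is a component of $Y_j$. Hence there are at most $B$ such translates.

The stabilizer $H$ of $Z$ in $\G$ is a proper closed subgroup. It is defined in $\G$ by equations of degree at most $B$, and so are its conjugates. Starting from $\gamma_0=1$, we choose $\gamma_i\in F^i$ so that the groups $H_i=\bigcap_{p\le i}\gamma_pH\gamma_p^{-1}$ have strictly decreasing dimension. Suppose $H_i$ is infinite. Then $H_i^0$ is not normal in $\G$, so $H_i^0\not\subset sH_is^{-1}$ for some $s\in F$. We may then take $\gamma_{i+1}=s\gamma_p$ for a suitable $p\le i$.

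For some $i<n^2$ the group $H_i$ is finite, and then $|H_i|\le B^{n^2}$. On $F^m$, the map $\gamma\mapsto(\gamma\gamma_pZ)_{p\le i}$ takes at most $B^{n^2}$ values. Each of its fibres lies in a coset of $H_i$. Thus $|F^m|\le B^{2n^2}$.
\end{proof}

\begin{corollary}\label{highdeg}
Under (H), the hypotheses of Proposition \ref{place} hold for $D=8n^2$ and suitable $T$ and $L$.
\end{corollary}

\begin{proof}
We have $\dim E_{n^3D}\le(8n^5+1)^{n^2}<2^{n^3}$. So there is $T=jD$ with $1\le j\le n^3$ and $\dim E_T\le2\dim E_{T-D}$. By Proposition \ref{growth}, $|F^m|>T^{2n^4}$ for some $m\le n^{O(1)}$. By Lemma \ref{escape} we may take $L=n^2(m+n^2)$.
\end{proof}

\section{Ping-pong}\label{PP}

In this section we construct the free pair.

\begin{proposition}\label{free}
Under (H), $F^{n^{O(1)}}$ contains two free generators of a non-abelian free group.
\end{proposition}

The words have the same shape as in \cite{Tits,strong}, but we follow singular values instead of eigenvalues. Fix $k$, $L$ and $M$ as given by Corollary \ref{highdeg} and Proposition \ref{place}. Write $X\lesssim Y$ for $X\le M^{O(n)}Y$, and $X\asymp Y$ for $X\lesssim Y\lesssim X$. For $z\in\G(k)$ put
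\[ \omega_j(z)=\|\Lambda^jz\|=s_1(z)\cdots s_j(z),\qquad \delta_j(z)=\frac{s_j(z)}{s_{j+1}(z)}=\frac{\omega_j(z)^2}{\omega_{j-1}(z)\omega_{j+1}(z)}. \]
As $\det z=1$, we have $\omega_j(z^{-1})=\omega_{n-j}(z)\ge1$. Multiplying $z$ by an element of $F^L$ changes $\omega_j(z)$ by a factor of at most $M^n$.

\subsection{Transversality}
Call an index $1\le j<n$ \emph{admissible}, unless $\G=SO_n$, $n\equiv2\pmod4$ and $j=n/2$.

\begin{lemma}\label{trans}
Let $z\in\G(k)$, let $e,e'\in\{\pm1\}$, and let $j$ be admissible. There is $u\in U$ with $\omega_j(z^euz^{e'})=\omega_j(z^e)\omega_j(z^{e'})$.
\end{lemma}

\begin{proof}
By the Cartan decomposition we may assume that $z=t\in\T(k)$. If $e=e'$, take $u=1$. Otherwise, list the indices $i_1,\dots,i_n$ by decreasing $|t_i|$. It suffices to find an element of the Weyl group that sends the last $j$ indices of the list onto the first $j$. For $SL_n$ this is clear. For the other groups we can arrange that $i_{n+1-l}=i_l^*$. The permutation $i\mapsto i^*$ then works, and it lies in the Weyl group unless $\G=SO_n$ with $n\equiv2\pmod4$. In that case modify it so as to fix $i_{n/2}$ and $i_{n/2+1}$. The result lies in the Weyl group and works for $j\ne n/2$.
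\end{proof}

Fix a sign. Pairing $\Lambda^j(z^eg^{\pm1}z^{e'})$ with a suitable unit vector and unit covector gives a function of $g$ of norm $\omega_j(z^e)\omega_j(z^{e'})$. Its degree is at most $n$ for the exponent $+1$, and at most $n^2$ for the exponent $-1$. By Proposition \ref{place}(ii), any family of conditions
\begin{equation}\label{cond}
\omega_j(z^eg^{\pm1}z^{e'})\ge M^{-1}\omega_j(z^e)\omega_j(z^{e'})\qquad(j\text{ admissible})
\end{equation}
of total degree at most $8n^2$ is satisfied by a single $g\in F^L$.

\subsection{An element contracting in both directions}

\begin{lemma}\label{both}
There are $y\in F^{n^{O(1)}}$ and an admissible index $p$ such that $\delta_p(y)\gtrsim M^{n^2}$ and $\delta_p(y^{-1})\gtrsim M^{n^2}$.
\end{lemma}

\begin{proof}
Choose $a\in F^{n^{O(1)}}$ with $\|a\|\ge M^{n^3}$. By \eqref{cond} there is $g\in F^L$ such that $y=aga^{-1}$ satisfies
\[ \omega_j(y)\asymp\omega_j(a)\,\omega_{n-j}(a) \]
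for all admissible $j$. Thus $\omega_j(y)\asymp\omega_{n-j}(y)$ for all $j$, the case $j=n/2$ being trivial. Hence $\delta_j(y)\asymp\delta_j(y^{-1})$ for all $j$. Since $\prod_j\delta_j(y)\ge\|y\|\ge\|a\|/M$, there is $p$ with $\delta_p(y)\ge M^{n^2-1}$.

It remains to show that $p$ is admissible. Suppose $\G=SO_{2r}$ with $r$ odd. Write $a=utu'$. Let $I$ index the $r$ largest entries of $t$, chosen so that its complement is $I^*$. Then $y$ has the same singular values as $tg't^{-1}$, where $g'=u'gu'^{-1}$. For a set $P$ of $r$ indices put $t_P=\prod_{i\in P}t_i$. The entries of $\Lambda^r(tg't^{-1})$ are $t_Pt_Q^{-1}\det g'_{P,Q}$.

The space $W$ spanned by the $e_i$, $i\in I^*$, is maximal totally singular, and $g'W$ belongs to the same one of the two families of such spaces. So $\dim(g'W\cap W)\equiv r\pmod2$. This intersection is therefore non-zero, which means that $\det g'_{I,I^*}=0$. For every other pair $(P,Q)$,
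\[ |t_P/t_Q|\le\omega_r(a)^2/\delta_r(a)=\omega_{r-1}(a)^2. \]
Hence $\omega_r(y)\lesssim\omega_{r-1}(a)^2\asymp\omega_{r-1}(y)=\omega_{r+1}(y)$. So $\delta_r(y)\lesssim1$, and $p\ne r$ because $n$ is large.
\end{proof}

\subsection{Proof of Proposition \ref{free}}
Take $y$ and $p$ from Lemma \ref{both}, and write $\omega=\omega_p$. By \eqref{cond}, choose $h\in F^L$ with $\omega(yhy)\gtrsim\omega(y)^2$ and $\omega(y^{-1}h^{-1}y^{-1})\gtrsim\omega(y^{-1})^2$. Put $x=yh$. Next choose $c\in F^L$ satisfying the eight conditions
\[ \omega(x^ec^{\pm1}x^{e'})\gtrsim\omega(x^e)\omega(x^{e'}). \]
Consider the four letters $x^{\pm1}$ and $cx^{\pm1}c^{-1}$. There is $\kappa=M^{-O(n)}\le1$ such that, for every reduced two-letter word $ss'$,
\begin{equation}\label{aval}
\omega(ss')\ge\kappa\,\omega(s)\omega(s'),\qquad\delta_p(s)\ge M^{n^2-O(n)}\ge100/\kappa^2.
\end{equation}
We conclude with the cone argument behind the avalanche principle of Goldstein and Schlag \cite{GS}.

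Let $A_s$ be a scalar multiple of $\Lambda^ps$ of norm $1$. By \eqref{aval}, it lies within $\kappa^2/100$ of an operator $w\mapsto\varphi_s(w)\xi_s$, where $\|\varphi_s\|=\|\xi_s\|=1$. If $ss'$ is reduced, then $\|A_sA_{s'}\|\ge\kappa$, and so $|\varphi_s(\xi_{s'})|\ge\kappa/2$. Hence, whenever $\|w\|\le\kappa/4$,
\[ A_s(\xi_{s'}+w)=\alpha(\xi_s+w')\quad\text{with}\quad|\alpha|\ge\frac\kappa4,\quad\|w'\|\le\frac{2\kappa^2}{100}\cdot\frac4\kappa\le\frac\kappa4. \]
Also $\omega(s)\ge\delta_p(s)^{1/2}\ge10/\kappa$. So the same holds for $\Lambda^ps$ in place of $A_s$, with $|\alpha|\ge2$. Apply a reduced word of length $m\ge1$ to $\xi_s$, where $s$ is its last letter. By induction the image has norm at least $\frac34\cdot2^m>1$. The word is therefore non-trivial, and $x$ and $cxc^{-1}$ are free generators. \qed

\section{Proof of Theorems \ref{main} and \ref{second}}

We return to the notation of the introduction. Let $\Omega$ be an algebraic closure of $K$.

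\subsection{Reduction to a classical group}
Since $\Gamma$ is not virtually solvable, the adjoint semisimple quotient of $\mathbb L^0$ is non-trivial. It is a product of at most $d$ simple groups, each of rank at most $d$. Let $\mathbb H$ be one of them. Let $\Gamma_1$ consist of the elements of $\Gamma$ that preserve $\mathbb H$ and act on it by inner automorphisms. A connected Dynkin diagram has at most six automorphisms, so $[\Gamma:\Gamma_1]\le6d$. We obtain a homomorphism $\phi:\Gamma_1\to\mathbb H(\Omega)$. Its image is Zariski-dense, because $\Gamma_1$ contains $\Gamma\cap\mathbb L^0$.

Fix $m\ge12d$. By Schreier's lemma, $F^m\cap\Gamma_1$ generates $\Gamma_1$. Put $F'=\phi(F^m\cap\Gamma_1)$. A free pair in $(F')^N$ lifts to a free pair in $F^{mN}$. In characteristic zero, $\mathrm{Lie}(\mathbb H)$ is a subquotient of the $\Gamma_1$-module $\mathfrak{gl}_d$. So if $K=\overline\Q$, then at every place
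\begin{equation}\label{adj}
\rho_v(\Ad F')\le\rho_v(F)^{2m}.
\end{equation}

Suppose that $\mathbb H$ has rank at most $n_0$, and take $m=12d$. Then $\mathbb H$ is linear of bounded degree. The theorems of \cite{strong,HG} quoted in the introduction give a free pair in $F^{O(d)}$. If $K=\overline\Q$, they also give $1/\hh(F)=O(d)$, by \eqref{adj}. This is stronger than the bounds claimed.

Otherwise there is an isogeny $\G\to\mathbb H$, where $\G$ is as in Section \ref{local} and $n_0\le n\le2d+1$. (For type $B_r$ in characteristic $2$, use the special isogeny from $Sp_{2r}$.) Let $F_1$ be the preimage of $F'$ in $\G(\Omega)$. It is finite and symmetric, contains $1$, and generates a Zariski-dense subgroup. The kernel of the isogeny is finite, so a free pair in $F_1^N$ yields one in $F^{mN}$.

If $K=\overline\Q$, we also have
\begin{equation}\label{compare}
\hh(F_1)\le2m\,\hh(F).
\end{equation}
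Indeed, inspection of the roots shows that the spectral radius of $g\in\G(k_v)$ is at most that of $\Ad g$. Since $F_1^{n^2}$ spans the matrix algebra, $\|g\|$ is bounded by a constant, independent of $g$, times $\max\{|\tr(gb)|:b\in F_1^{n^2}\}$. Hence $\rho_v(F_1)\le\rho_v(\Ad F')$, and \eqref{compare} follows from \eqref{adj}.

\subsection{Transcendental traces}
Suppose that some element of $\langle F_1\rangle$ has a trace $t$ that is transcendental over the prime field. Let $K'$ be the field generated by the entries of $F_1$, and extend $t$ to a transcendence basis $t,t_2,\dots,t_l$ of $K'$. Let $K_0\subset\Omega$ be the algebraic closure of the field generated by $t_2,\dots,t_l$. Then $K_0K'$ is the function field of a curve over $K_0$. At a pole $v$ of $t$ we have $\rho_v(F_1)>1$. So (H) holds, and Proposition \ref{free} gives a free pair in $F^{md^{O(1)}}$.

Suppose instead that all traces are algebraic over the prime field. Being absolutely irreducible, $\langle F_1\rangle$ is then conjugate to a group of matrices with algebraic entries. In positive characteristic this would make it finite, which it is not. Taking $m=12d$, we have proved Theorem \ref{main} in case (a).

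\subsection{Algebraic traces}
In characteristic zero, we conjugate $F_1$ into $GL_n(\overline\Q)$. The invariant form, if there is one, is determined up to a scalar by linear equations over $\overline\Q$, and we can put it in standard shape over $\overline\Q$. So we may assume that $F_1\subset\G(\overline\Q)$. Applying Proposition \ref{free} to a power of $F_1$, we find a free pair in $F^N$ with
\begin{equation}\label{final}
N\le m\,d^{O(1)}\big\lceil1/\hh(F_1)\big\rceil.
\end{equation}
Take $m=12d$. Proposition \ref{gram} gives $\hh(F_1)\ge d^{-O(d)}$. By \eqref{final} and \eqref{compare}, we obtain the general bounds $N\le d^{Cd}$ and $\hh(F)\ge d^{-Cd}$.

For the bounds involving $\tau(F)$, we choose $\mathbb H$ and $m$ with more care. Let $\gamma\in F^{\tau(F)}$ have an eigenvalue on $\mathfrak s$ that is not a root of unity. Some power of $\gamma$ lies in $\mathbb L^0$, and has such an eigenvalue on the Lie algebra of some simple factor. Take this factor for $\mathbb H$, and put $m=12d\,\tau(F)$. The cases of bounded rank and of transcendental traces are covered above.

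In the remaining case, note that $\gamma^j\in\Gamma_1$ for some $1\le j\le6d$. Let $a\in F_1$ be a preimage of $\phi(\gamma^j)$. Then $\Ad a$, and hence $a$, has an eigenvalue that is not a root of unity. Proposition \ref{idem} gives $\hh(F_1)\ge n^{-22}$. By \eqref{final} and \eqref{compare}, we get $N\le d^C\tau(F)$ and $\hh(F)\ge d^{-C}/\tau(F)$.

\subsection{Cases (b) and (c)}
It remains to show that $\tau(F)\le d^8$ in these cases. Put $s=\dim\mathfrak s$, so that $3\le s\le d^2$. Let $\chi$ be the character of $\Ad_{\mathfrak s}$, and suppose that $\tau(F)>s^4$.

(b) The eigenvalues of $\Ad_{\mathfrak s}(\gamma)$ are ratios of eigenvalues of $\gamma$. If $\Gamma$ is neat, they are therefore all equal to $1$ for $\gamma\in F^{s^4}$. So $\chi-s$ vanishes on this set. It is a matrix coefficient of a representation of dimension $s^2+1$. By Lemma \ref{linear} it vanishes on $\Gamma$, and hence on $\mathbb L^0$. This is impossible, since $\chi$ is not constant on a maximal torus.

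(c) The algebra spanned by $\Ad_{\mathfrak s}(\Gamma)$ is semisimple, and has a basis taken from $\Ad_{\mathfrak s}(F^{s^2})$ and containing $1$. Its trace form is non-degenerate, and the values of $\chi$ on $F^{2s^2+1}$ lie in a cyclotomic field $K_1$. In this basis, left multiplication by the elements of $F$ is therefore given by matrices over $K_1$. It follows that $\chi(\Gamma)\subset K_1$.

These matrices define a representation of $\Gamma$ of dimension at most $s^2$, with the same eigenvalues as $\Ad_{\mathfrak s}$. We now use \cite[Lemma 2.1(a)]{strong}: for a finite set $S\ni1$ of $l\times l$ matrices over an ultrametric local field, $\rho(S)$ is the maximum of $|\lambda|^{1/q}$ over all $q\le l^2$ and all eigenvalues $\lambda$ of elements of $S^q$. Since $\tau(F)>s^4$, the image of $F$ has $\rho_v=1$ at each finite place of $K_1$. So all adjoint traces are integers of $K_1$, contrary to (c).

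This completes the proof of Theorems \ref{main} and \ref{second}. \qed

\begin{remark}\label{left}
Let $F\subset\G(\overline\Q)$ be as in Section \ref{heights}. If $|F^m|\ge\exp(n^5)$, then Lemma \ref{escape} and Proposition \ref{gram} give $\hh(F)\ge1/(n^2(m+n^2))$. Thus the polynomial bound would hold for all linear groups if the balls of such a set always reached the size $\exp(n^5)$ at a radius polynomial in $n$. We have not been able to prove this.
\end{remark}

\section{Applications}

We finish by proving the two corollaries.

\begin{proof}[Proof of Corollary \ref{corgrowth}]
A free pair $a,b\in F^N$ gives $|F^{Nm}|\ge2^m$. The restriction of $\ell^2(\Gamma)$ to $\langle a,b\rangle$ is a multiple of the regular representation. By non-amenability, $a$ or $b$ moves any given unit vector by at least an absolute constant $c>0$. One of its $N$ letters then moves it by at least $c/N$.
\end{proof}

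\begin{proof}[Proof of Corollary \ref{margulis}]
Embed the isometry group in $GL_{n+1}(\mathbb R)$ so that $\log\|\gamma\|=d(x,\gamma x)$. Let $F$ be the finite set in the statement, and suppose that $\Gamma=\langle F\rangle$ is not cyclic. Then $\Gamma$ is non-elementary, and so is each of its non-trivial normal subgroups. The kernel of $\Ad_{\mathfrak s}$ is virtually solvable, hence trivial. The non-trivial elements of $\Gamma$ are loxodromic, so their images under $\Ad_{\mathfrak s}$ are semisimple of infinite order. Thus $\tau(F)=1$, and Theorem \ref{second} gives a free pair $a,b\in F^N$ with $N\le n^{O(1)}$.

Put $m=10(n+1)^2$. If $C'$ is large, the $2^m$ positive words of length $m$ in $a,b$ have norm at most $2$, and so do their inverses. The ball of radius $2$ in $M_{n+1}(\mathbb R)$ is covered by $129^{(n+1)^2}$ sets of diameter at most $1/16$. One of these sets contains more than $4m+1$ of our words. Multiplying them by the inverse of one of them, we find more than $4m+1$ elements of $\langle a,b\rangle$ that have length at most $2m$ and lie within $1/8$ of the identity.

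If $g$ and $h$ lie within $1/8$ of the identity, then $\|ghg^{-1}h^{-1}-1\|\le\frac12\|h-1\|$. In a free group, the iterated commutators $[g,[g,\dots,[g,h]]]$ of two non-commuting elements are never trivial. So, as in Zassenhaus' argument, discreteness forces our elements to commute with one another. They therefore lie in a cyclic subgroup of $\langle a,b\rangle$. Such a subgroup has at most $4m+1$ elements of length at most $2m$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} O. Becker and E. Breuillard, \emph{Uniform spectral gaps, non-abelian Littlewood--Offord and anti-concentration for random walks}, arXiv:2512.15364.

\bibitem{BoGu} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{strong} E. Breuillard, \emph{A strong Tits alternative}, arXiv:0804.1395.

\bibitem{HG} E. Breuillard, \emph{A height gap theorem for finite subsets of $GL_d(\overline{\Q})$ and nonamenable subgroups}, Ann. of Math. 174 (2011), 1057--1110.

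\bibitem{BrGe} E. Breuillard and T. Gelander, \emph{Uniform independence in linear groups}, Invent. Math. 173 (2008), 225--263.

\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BT} F. Bruhat and J. Tits, \emph{Groupes r\'eductifs sur un corps local I}, Publ. Math. IH\'ES 41 (1972), 5--251.

\bibitem{CHL} L. Chen, S. Hurtado and H. Lee, \emph{A height gap in $GL_d(\overline{\Q})$ and almost laws}, arXiv:2110.15404.

\bibitem{Con} B. Conrad, \emph{Reductive group schemes}, in Autour des sch\'emas en groupes I, Panor. Synth\`eses 42/43, Soc. Math. France, 2014.

\bibitem{EMO} A. Eskin, S. Mozes and H. Oh, \emph{On uniform exponential growth for linear groups}, Invent. Math. 160 (2005), 1--30.

\bibitem{GS} M. Goldstein and W. Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001), 155--203.

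\bibitem{GH} R. Grigorchuk and P. de la Harpe, \emph{Limit behaviour of exponential growth rates for finitely generated groups}, Monogr. Enseign. Math. 38 (2001), 351--370.

\bibitem{Hei} J. Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. 24 (1983), 239--277.

\bibitem{SS} R. Sauer and E. Schesler, \emph{Non-uniform exponential growth and the decay of growth rates in growing dimensions}, arXiv:2605.30163.

\bibitem{Tits} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972), 250--270.

\end{thebibliography}

\end{document}
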